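\documentclass[reqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec}
\titleformat{\section}[block]{\large\bfseries\filcenter}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\bfseries}{}{0pt}{}[.]
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{Atheorem}{Theorem}
\newtheorem{Acorollary}[Atheorem]{Corollary}
\newtheorem{Btheorem}{Theorem}
\newtheorem{Ctheorem}{Theorem}
\renewcommand{\theAtheorem}{A\arabic{Atheorem}}
\renewcommand{\theBtheorem}{B\arabic{Btheorem}}
\renewcommand{\theCtheorem}{C\arabic{Ctheorem}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathbf F}
\newcommand{\EE}{\mathbf E}
\newcommand{\NN}{\mathbf N}
\newcommand{\1}{\mathbf 1}
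\newcommand{\Var}{\mathrm{Var}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\,\overline{\otimes}\,}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

\title{Sharp endpoints for noncommutative strong maximals\\ and for the free Poisson semigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact range of the noncommutative Jessen/Marcinkiewicz/Zygmund theorem. Martingales in $d$ parameters are known to converge bilaterally almost uniformly for data in $L\log^{2(d-1)}L$. We show that every positive integrable operator outside this class has a rearrangement whose averages over dyadic rectangles are unbounded in every nonzero corner.

We also prove the endpoint C\'ordoba/Fefferman/Guzm\'an inequality: a composition of $d$ subunital positive families of weak type $(1,1)$ is of weak type $(\Phi,\Phi)$ for $\Phi(s)=s(1+\log_+s)^{2(d-1)}$. These two results settle two conjectures of Conde-Alonso, Gonz\'alez-P\'erez and Parcet.

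Finally, we solve their problem on the free group. The free Poisson semigroup is of weak type $(1,1)$, and hence converges to the initial data on the whole of $L_1(\LL\FF_2)$. The same holds for every symmetric Markovian semigroup which is bounded analytic on $L_\infty$ and satisfies $\Gamma_2\ge0$. For the $d$-parameter free Poisson semigroup the exact class is again $L\log^{2(d-1)}L$.
\end{abstract}

\section*{Introduction}

Let $f$ be integrable on $[0,1]^d$. For $n\in\NN^d$, let $\EE_nf$ be its average over the dyadic rectangles with sides $2^{-n_1},\dots,2^{-n_d}$. If $d=1$ these averages recover $f$ almost everywhere, because their supremum is of weak type $(1,1)$. Each further direction costs a logarithm. Put $\Phi_m(s)=s(1+\log_+s)^m$. Jessen, Marcinkiewicz and Zygmund \cite{JMZ} proved that
\begin{equation}\tag{JMZ}\label{JMZ}
f\in L\log^{d-1}L\quad\Longrightarrow\quad \EE_nf\to f\ \text{ a.e. as } n_1,\dots,n_d\to\infty,
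\end{equation}
and no larger Orlicz class has this property \cite{JMZ,Sa}. The corresponding maximal inequality, in the form given by de Guzm\'an \cite{Gu} and by C\'ordoba and Fefferman \cite{CF}, is
\begin{equation}\tag{CFG}\label{CFG}
\Big|\Big\{\sup_n|\EE_nf|>\lambda\Big\}\Big|\lesssim\int\Phi_{d-1}\Big(\frac{|f|}{\lambda}\Big).
\end{equation}

\subsection*{Noncommutative maximal inequalities}
Let $\M$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $\Phi$ be a Young function. A family $(A_\alpha)$ of positive maps is of \emph{weak type $(\Phi,\Phi)$} with constant $C$ if, for all $f\ge0$ and $\lambda>0$, some projection $q\in\M$ satisfies
\[
qA_\alpha(f)q\le\lambda q\ \text{ for all }\alpha,\qquad \tau(q^\perp)\le C\,\tau\big(\Phi(f/\lambda)\big).
\]
Weak type $(1,1)$ is the case $\Phi(s)=s$. It holds for martingales by Cuculescu's theorem \cite{Cu} and for ergodic means by Yeadon's \cite{Ye}. A net $f_\alpha$ converges to $f$ \emph{bilaterally almost uniformly} (b.a.u.) if there are projections $q$, with $\tau(q^\perp)$ arbitrarily small, such that $\|q(f_\alpha-f)q\|_\infty\to0$.

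The constant in the noncommutative Doob inequality grows like $(p-1)^{-2}$ as $p\to1$ \cite{JX1,JX2}, so one expects each direction to cost two logarithms. Conde-Alonso, Gonz\'alez-P\'erez and Parcet \cite{CGP} studied \eqref{JMZ} and \eqref{CFG} from this point of view, and applied their methods to the free group. In each of these three directions they left the optimal statement open. We prove all three.

\subsection*{A. The range of the Jessen-Marcinkiewicz-Zygmund theorem}
By \cite[Corollary A2]{CGP} and its $d$-parameter extension, multiparametric martingales converge b.a.u.\ for data in $L\log^{2(d-1)}L$. The same follows from the method of Hong and Sun \cite{HS}. It is conjectured in \cite[Conjecture B3]{CGP} that, for $d=2$, this class is optimal both for convergence and for the weak type. In view of \eqref{JMZ}, this has to be tested on genuinely noncommutative examples. We use two.
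\begin{itemize}
\item[(R)] \emph{Rectangles.} $\M=L_\infty([0,1]^d)\wt\R$, where $\R$ is the hyperfinite $\mathrm{II}_1$ factor, and $A_n=\EE_n\otimes\id$, with $n_1,\dots,n_d\to\infty$. Since $\R\cong\R^{\otimes d}$, this is a tensor product of $d$ filtrations.
\item[(F)] \emph{Free Poisson means.} $\M=\LL\FF_d$, where $\FF_d=\langle a_1,\dots,a_d\rangle$ is the free group, and
\[
A_t\lambda_w=\exp\Big(-\sum_rt_r|w|_r\Big)\lambda_w,\qquad t_1,\dots,t_d\to0^+.
\]
Here $|w|_r$ counts the letters $a_r^{\pm1}$ in $w$. Thus $A_t=P_{t_1}*\dots*P_{t_d}$ is a free product of classical Poisson semigroups.
\end{itemize}

\begin{Atheorem}\label{A1}
Let $d\ge2$, let $(A_\alpha)$ be {\rm(R)} or {\rm(F)}, and let $f\in L_1(\M)_+$.
\begin{enumerate}
\item If $f\in L\log^{2(d-1)}L(\M)$, then $A_\alpha f\to f$ b.a.u.
\item Otherwise there is $g\in L_1(\M)_+$, with the same distribution as $f$, such that
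\[
\limsup_\alpha\|qA_\alpha(g)q\|_\infty=\infty\quad\text{for every nonzero projection }q\in\M.
\]
\end{enumerate}
\end{Atheorem}

So $L\log^{2(d-1)}L$ is the largest rearrangement invariant class of convergence. A classical statement of this kind is due to Stokolos \cite{Sto}. For (R), part (i) is the known result quoted above. For (F) with $d=2$, part (i) is stated in \cite[Section 4]{CGP}. The argument indicated there needs convergence on $L_1$ for one of the two factors, which Theorem \ref{C1} below supplies. Part (ii) is new in both cases, and its proof gives the conjecture.

\begin{Acorollary}\label{A2}
Let $d\ge2$ and let $(A_\alpha)$ be {\rm(R)} or {\rm(F)}. Suppose that $(A_\alpha)$ is of weak type $(\Phi,\Phi)$, or that $A_\alpha f$ converges b.a.u.\ for every $f\in L_\Phi(\M)$. Then $\Phi(s)\ge c\,s\log^{2(d-1)}s$ for some $c>0$ and all large $s$.
\end{Acorollary}

Gonz\'alez-P\'erez, Parcet and P\'erez Garc\'ia \cite{GPP} proved by interpolation that, for $d=2$, weak type $(\Phi,\Phi)$ excludes $\Phi(s)=o(s\log^2s)$. They left the convergence problem open. Recently Ghorui, Mondal and Ray \cite{GMR} showed that the noncommutative Rota theorem fails in $L\log^\beta L$ for $\beta<2$. Their example composes expectations which do not commute, so it does not apply to product filtrations. Like \cite{GMR,HR}, we start from triangular truncations, following \cite{JX1}. We then use independent copies, as in Stein's maximal principle \cite{St}.

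\subsection*{B. The endpoint C\'ordoba-Fefferman inequality}
For two commuting filtrations, \cite[Theorem B2]{CGP} gives a form of \eqref{CFG} with logarithmic exponent $2+\varepsilon$. The exponent $2$ is \cite[Conjecture B1]{CGP}, and the question is raised again in \cite{GPP}. The estimate of \cite{HS} has exponent $2$, but bounds $\lambda\tau(q^\perp)$ only by an Orlicz norm of $f$. We prove the conjecture in every dimension and without commutativity.

\begin{Btheorem}\label{B1}
For $1\le r\le d$, let $(A^{[r]}_\alpha)_\alpha$ be a family of bounded positive maps on $L_1(\M)$ with $A_\alpha^{[r]}\1\le\1$, of weak type $(1,1)$ with constant $\kappa$. Given $f\in L_1(\M)_+$ and $\lambda>0$, there is a projection $q$ such that
\begin{enumerate}
\item $q\,A^{[1]}_{\alpha_1}\cdots A^{[d]}_{\alpha_d}(f)\,q\le\lambda q$ for all $\alpha_1,\dots,\alpha_d$.
\item $\displaystyle\tau(q^\perp)\le C_d\,\kappa^d\,\tau\Big\{\frac f\lambda\Big(1+\log_+\frac f\lambda\Big)^{2(d-1)}\Big\}$.
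\end{enumerate}
\end{Btheorem}

This covers tensor products, free products and arbitrary compositions of filtrations or ergodic means. The exponent is optimal by Corollary \ref{A2}.

\subsection*{C. The free Poisson semigroup}
The maps $S_t\lambda_w=e^{-t|w|}\lambda_w$ form a Markovian semigroup on $\LL\FF_2$ \cite{Ha}. Junge and Xu \cite{JX2} proved that $S_tf\to f$ b.a.u.\ for $f\in L_p$, $p>1$, and Hu \cite{Hu} reached $L\log^2L$. In \cite[Theorem C2]{CGP} this class is enlarged by the integrable operators supported on words without sign changes. Whether convergence holds on all of $L_1$ is \cite[Problem C1]{CGP}. It does.

\begin{Ctheorem}\label{C1}
Let a discrete group $G$ act on a tree with base vertex $o$. Put $\ell(g)=\mathrm{dist}(o,go)$ and $S_t\lambda_g=e^{-t\ell(g)}\lambda_g$. For every finite von Neumann algebra $\N$, the family $(\id\otimes S_t)_{t>0}$ is of weak type $(1,1)$ on $\N\wt\LL G$ with an absolute constant. In particular, for the free Poisson semigroup on any number of generators,
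\[
S_tf\to f\ \text{ b.a.u.\ as }t\to0^+,\qquad\text{for every }f\in L_1(\LL\FF_d).
\]
\end{Ctheorem}

Other summation methods on $L_1$ of group algebras are treated in \cite{HWWX} by transference from Euclidean space. We deduce Theorem \ref{C1} from an intrinsic criterion instead. Write $\Var_s(x)=S_s(x^*x)-|S_sx|^2$.

\begin{Ctheorem}\label{C2}
Let $(S_t)$ be a symmetric Markovian semigroup on $(\M,\tau)$ such that:
\begin{itemize}
\item[{\rm(An)}] $t\mapsto S_t$ is of class $C^3$ on $(0,\infty)$ for the operator norm on $\M$, and $\|t^m\partial_t^mS_t\|\le\kappa$ for $m=1,2,3$.
\item[$(\Gamma_2)$] $\Var_s(S_tx)\le S_t\Var_s(x)$ for all $s,t>0$ and $x\in\M$.
\end{itemize}
Then $(S_t)_{t>0}$ is of weak type $(1,1)$, with a constant depending only on $\kappa$. Moreover, $S_tf\to f$ b.a.u.\ as $t\to0^+$ for every $f\in L_1(\M)$.
\end{Ctheorem}

Condition (An) holds when the semigroup is bounded analytic on $\M$. Condition $(\Gamma_2)$ is an integrated form of the Bakry--\'Emery criterion $\Gamma_2\ge0$, see \cite{BGL,JM}. In the proof, Cuculescu's projections are replaced by products of smooth contractions, each of which removes a small fraction of the bad set at one scale. This is similar in spirit to Lindenstrauss' random covering \cite{Li}. Condition $(\Gamma_2)$ yields a covering lemma for these products, which controls a lacunary sequence of resolvents. Analyticity writes $S_t$ as a bounded operator applied to a resolvent. We show that this operator stays bounded after conjugation by the products, although their inverses are not uniformly bounded. That step resembles Davies' use of exponential weights \cite{Da}.

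\section{Preliminaries}

\subsection*{Notation}
A map on $\M$ is \emph{Markovian} if it is normal, unital, completely positive and trace preserving. It then extends to a contraction on each $L_p(\M)$. It is \emph{symmetric} if $\tau(xTy)=\tau(T(x)y)$. Semigroups are pointwise weak-$*$ continuous. We write $L\log^mL$ for the Orlicz space of $\Phi_m$, and $|x|^2=x^*x$. Projections satisfy $\tau(e-e\wedge q)\le\tau(q^\perp)$.

\subsection*{Two standard reductions}
The first is a compactness argument going back to \cite{Ye}. The second is the Banach principle.

\begin{lemma}\label{compact}
Let $(h_\alpha)\subset L_1(\M)_+$. Suppose that for each finite set of indices there is a contraction $x\in\M$ with $\tau(\1-xx^*)\le\sigma$ and $x^*h_\alpha x\le\mu\1$ for those indices. Then some projection $q$ satisfies $\tau(q^\perp)\le2\sigma$ and $qh_\alpha q\le4\mu q$ for all $\alpha$.
\end{lemma}

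\begin{proof}
The operator $y=xx^*$ satisfies $0\le y\le\1$, $\tau(\1-y)\le\sigma$ and $yh_\alpha y\le\mu\1$. The last condition says that $\|h_\alpha^{1/2}yz\|_2^2\le\mu\|z\|_2^2$ for all $z\in\M$, so it is weak-$*$ closed. By compactness one $y$ works for all $\alpha$. Let $q=\1_{[1/2,1]}(y)$. Then $q^\perp\le2(\1-y)$, and $q=yz$ with $\|z\|_\infty\le2$.
\end{proof}

\begin{lemma}\label{banach}
Let $(A_\alpha)$ be a net of positive maps of weak type $(\Phi_m,\Phi_m)$. Suppose that $\|A_\alpha x-x\|_\infty\to0$ for $x$ in a self-adjoint subspace of $\M$ which is dense in $L\log^mL(\M)$. Then $A_\alpha f\to f$ b.a.u.\ for every $f\in L\log^mL(\M)$.
\end{lemma}

\begin{proof}
We may assume $f=f^*$. Given $\delta>0$, choose self-adjoint $x_n$ in the subspace with $\tau(\Phi_m(n|f-x_n|))\le\delta2^{-n}$. Apply the weak type and Chebyshev's inequality to $|f-x_n|$ at height $1/n$. This gives projections $q_n$ with $\tau(q_n^\perp)\lesssim\delta2^{-n}$, whose compressions of $f-x_n$ and of all $A_\alpha(f-x_n)$ have norm at most $1/n$. Then $q=\bigwedge q_n$ satisfies $\tau(q^\perp)\lesssim\delta$ and $\limsup_\alpha\|q(A_\alpha f-f)q\|_\infty\le2/n$ for every $n$.
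\end{proof}

\subsection*{Oscillation}
Let $T$ be Markovian, with a normal Stinespring dilation $T(x)=V^*\pi(x)V$, where $V$ is an isometry. Define $\nabla_Tx=\pi(x)V-Vx$ and
\[
\Omega_T(x)=|\nabla_Tx|^2=T(x^*x)-T(x^*)x-x^*T(x)+x^*x=\big(T(x^*x)-|Tx|^2\big)+|Tx-x|^2.
\]
Note that $\Omega_T(x)$ is affine in $T$ and that $\nabla_T\1=0$. For $b,x,y\in\M$, $0\le p\le\1$ and a self-adjoint contraction $c\in\M$, we have
\begin{align}
\nabla_T(xy)&=\pi(x)\nabla_Ty+(\nabla_Tx)y,\label{leibniz}\\
T(b^*pb)&\le2\,b^*T(p)b+2\,\Omega_T(b),\label{split}\\
\|T(cyc)-cT(y)c\|_\infty&\le2\,\|y\|_\infty\|\Omega_T(c)\|_\infty^{1/2}.\label{comm}
\end{align}
The first is immediate. For the second, write $T(b^*pb)=|\pi(p^{1/2})(Vb+\nabla_Tb)|^2$. The third follows from the identity $T(yc)-T(y)c=V^*\pi(y)\nabla_Tc$ and its adjoint.

\section{The converse of the Jessen-Marcinkiewicz-Zygmund theorem}

In this section $d\ge2$ and $(A_\alpha)$ is (R) or (F). These maps are Markovian; for (F) this also follows from Lemma \ref{tree}. Implicit constants depend only on $d$. Give $I_N=\{1,\dots,N\}^d$ the coordinatewise order, and put
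\[
\theta_N=N^{-2d-2},\qquad D(N)=\#\{j\in I_N:j_1\cdots j_d\le N\}\asymp N\log^{d-1}N\qquad(N\ge2).
\]

\begin{definition}
An \emph{$N$-block} consists of a projection $e$ of trace $\theta_N$, operators $(u_i)_{i\in I_N}$ with $u_iu_j^*=\delta_{ij}e$, and indices $(\alpha(n))_{n\in I_N}$, such that $v_n=N^{-d/2}\sum_{i\le n}u_i$ and $v=v_{(N,\dots,N)}$ satisfy
\begin{equation}\label{block}
\|A_{\alpha(n)}v-v_n\|_2\le3N^{-1}\theta_N^{1/2}\qquad(n\in I_N).
\end{equation}
\end{definition}

Since $vv^*=e$, the operator $h=v^*v$ is a projection of trace $\theta_N$. The next lemma attaches to $h$ a much larger projection $p$, almost orthogonal to every corner in which the averages of $h$ are small.

\begin{lemma}\label{test}
The algebra generated by an $N$-block contains a projection $p$, with $\tau(p)=D(N)\theta_N$, having the following property. If a projection $q\in\M$ satisfies $qA_{\alpha(n)}(h)q\le\eta\1$ for all $n\in I_N$, then
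\[
\tau(qp)\lesssim\frac{N^2\eta+1}{D(N)}\,\tau(p).
\]
\end{lemma}

\begin{proof}
The operators $u_i^*u_j$ are matrix units whose minimal projections have trace $\theta_N$. With respect to them, $\sum_n|v_n|^2$ has matrix $N^{-d}Q^{\otimes d}$, where $Q_{ij}=N+1-\max(i,j)$. Reversing the basis turns $Q$ into $(\min(i,j))_{i,j}$. The inverse of that matrix is a discrete Laplacian, with eigenvectors $(\sin i\omega_j)_i$ and eigenvalues
\[
2-2\cos\omega_j\le\Big(\frac{\pi j}N\Big)^2,\qquad\omega_j=\frac{(2j-1)\pi}{2N+1},\quad1\le j\le N.
\]
Let $p$ project onto the tensor products of eigenvectors of $Q$ with $j_1\cdots j_d\le N$. Then
\begin{equation}\label{frame}
\sum_{n\in I_N}|v_n|^2\ge\pi^{-2d}N^{d-2}p.
\end{equation}
By Kadison's inequality, $|eA_{\alpha(n)}(v)q|^2\le qA_{\alpha(n)}(h)q\le\eta\1$. The operator $eA_{\alpha(n)}(v)q$ has left support below $e$, so its $L_2$-norm is at most $(\eta\theta_N)^{1/2}$. Since $v_n=ev_n$, \eqref{block} gives $\|v_nq\|_2\le(\eta^{1/2}+3/N)\theta_N^{1/2}$. Summing the squares over $n$ and using \eqref{frame}, we get $\tau(qp)\le\pi^{2d}(N\eta^{1/2}+3)^2\theta_N$.
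\end{proof}

\begin{lemma}\label{blocks}
For every sequence of integers $N_m\ge2$ there are $N_m$-blocks such that:
\begin{enumerate}
\item $\tau(xy)=\tau(x)\tau(y)$ whenever $x$ and $y$ lie in the algebras generated by different blocks.
\item Given $\alpha_0$, all but finitely many blocks have all their indices beyond $\alpha_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the $m$-th block, writing $N=N_m$ and $\theta=\theta_N$.

\emph{Case} (R). Write $\R$ as an infinite tensor product of copies of itself. In the $m$-th copy choose a projection $e$ of trace $\theta$ and operators $y_i$, $i\in I_N$, with $y_iy_j^*=\delta_{ij}e$. This is possible because $N^d\theta\le1$. Let $(\epsilon_k)$ be the Rademacher functions and $L=N_1+\dots+N_{m-1}$. Put
\[
u_i(x)=\epsilon_{L+i_1}(x_1)\cdots\epsilon_{L+i_d}(x_d)\,y_i,\qquad\alpha(n)=(L+n_1,\dots,L+n_d).
\]
Then $A_{\alpha(n)}u_i=\1_{i\le n}u_i$, so the left side of \eqref{block} vanishes. Different blocks involve different binary digits and different copies of $\R$.

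\emph{Case} (F). For $k\ge1$ and $L\in\NN^d$ consider the word
\[
w(k,L)=a_1^{k}\,\big(a_2\,a_1^{L_1}\cdots a_d^{L_d}\,a_2\big)\,a_1^{-k}.
\]
Nonzero powers of the word in parentheses begin and end with $a_2^{\pm1}$. Hence any collection of these words with distinct values of $k$ is a free family. Reserve for our block distinct values $k_0$ and $(k_i)_{i\in I_N}$ not used before. Let $w_0=w(k_0,(1,\dots,1))$, and let $e$ be a spectral projection of $\lambda_{w_0}$ of trace $\theta$. For a large integer $\rho$ put
\[
w_i=w\big(k_i,(\rho^{2i_1},\dots,\rho^{2i_d})\big),\qquad u_i'=e\lambda_{w_i},\qquad\alpha(n)=(\rho^{-2n_1-1},\dots,\rho^{-2n_d-1}).
\]
For fixed $g\in\FF_d$ we have $|gw_i|_r=\rho^{2i_r}+O(1)$ as $\rho\to\infty$. So the symbol of $A_{\alpha(n)}$ at $gw_i$ tends to $\1_{i\le n}$. By Plancherel's identity and dominated convergence, $\|A_{\alpha(n)}u_i'-\1_{i\le n}u_i'\|_2\to0$. Define $v_n'$ and $v'$ from the $u_i'$, and fix $\rho>m$ so large that $\|A_{\alpha(n)}v'-v_n'\|_2\le N^d\theta$ for all $n$.

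It remains to make the $u_i'$ exactly orthogonal. Let $\N$ be the $\mathrm{II}_1$ factor generated by $\lambda_{w_0}$ and the $\lambda_{w_i}$. Let $U'$ be the column with entries $u_i'$, and let $E=\mathrm{diag}(e,\dots,e)\in M_{N^d}(\N)$, with the trace $\mathrm{Tr}\otimes\tau$. Freeness gives $\|u_i'u_j'^*\|_2=\theta$ for $i\ne j$, so $\|E-U'U'^*\|_2\le N^d\theta$. The trace of $E$ is at most $1$. We can therefore extend the polar part of $U'$ to a column $U=(u_i)$ over $\N$ with $UU^*=E$ and $U'=|U'^*|U$. Since $|1-\sqrt s|\le|1-s|$,
\[
\|v_n-v_n'\|_2\le\|U-U'\|_2\le\big\|E-|U'^*|\big\|_2\le N^d\theta=N^{-1}\theta^{1/2}.
\]
The triangle inequality gives \eqref{block}. Different blocks lie in free subalgebras.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A1} {\rm(ii)}]
For $k\ge1$ let $\mu_k=\tau(\1_{(2^k,2^{k+1}]}(f))$ and $s_k=2^kk^{2d-2}\mu_k$. By hypothesis $\sum s_k=\infty$. Put
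\[
\gamma_k=\max\Big\{\frac1k,\ \frac1{1+s_1+\dots+s_k}\Big\},\qquad N(k)=\lceil\gamma_k2^kk^{d-1}\rceil.
\]
Then $\gamma_k\to0$, and $\sum\gamma_ks_k=\infty$ by the Abel--Dini theorem. Also $N(k)\ge2^k$ and $D(N(k))\asymp\gamma_k2^kk^{2d-2}$.

For each $k$ take $\lfloor\mu_k/\theta_{N(k)}\rfloor$ blocks of size $N(k)$, and call them the blocks of generation $k$. List all the blocks by increasing generation and choose them as in Lemma \ref{blocks}. Let $h_m$ and $p_m$ be the projections of the $m$-th block. Since $D(N)\theta_N\le N^{-1}$,
\begin{equation}\label{diverge}
\sum_m\tau(p_m)\ge\sum_kD(N(k))\big(\mu_k-\theta_{N(k)}\big)=\infty.
\end{equation}

Let $z_k$ be the supremum of the $h_m$ of generation at least $k$. These projections decrease, and $\tau(z_k)\le\tau(\1_{(2^k,\infty)}(f))$. As $\M$ is diffuse, they belong to an increasing chain of projections $(z(s))_{0\le s\le1}$ with $\tau(z(s))=s$. Let $f^\downarrow$ be the decreasing rearrangement of $f$ and define $g=\int_0^1f^\downarrow(s)\,dz(s)$. Then $g$ has the distribution of $f$, and $g\ge2^kz_k\ge2^kh_m$ for every block of generation $k$.

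Suppose that $qA_\alpha(g)q\le\Lambda\1$ for all $\alpha$ beyond some $\alpha_0$. For all but finitely many blocks, Lemma \ref{test} applies with $\eta=\Lambda2^{-k}$, where $k$ is the generation. It gives
\[
\tau(qp_m)\lesssim(\Lambda\gamma_k+2^{-k})\,\tau(p_m)=o(\tau(p_m))\qquad(m\to\infty).
\]
Put $\sigma_n=\sum_{m\le n}\tau(p_m)$. Pairwise independence gives $\|\sigma_n^{-1}\sum_{m\le n}p_m-\1\|_2^2\le\sigma_n^{-1}$, which tends to $0$ by \eqref{diverge}. Consequently
\[
\tau(q)=\lim_n\frac1{\sigma_n}\sum_{m\le n}\tau(qp_m)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{A2}]
Assume the weak type, with constant $C$. Fix $\gamma>0$ and, for large $s$, take a block of size $N=\lceil\gamma s\log^{d-1}s\rceil$. Then $D(N)\asymp\gamma s\log^{2d-2}s$. Let $q$ be the weak type projection for $sh$ at height $1$. Lemma \ref{test} with $\eta=1/s$ gives $\tau(qp)\lesssim\gamma\tau(p)$. If $\gamma$ is small enough, depending only on $d$, we obtain
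\[
C\,\Phi(s)\theta_N\ge\tau(q^\perp)\ge\tau(q^\perp p)\ge\tfrac12D(N)\theta_N.
\]
This is the required bound.

Now assume convergence on $L_\Phi$. If the bound fails, there are $s_k\ge2^k$ with $\Phi(s_k)\le2^{-k}\Phi_{2d-2}(s_k)$. Choose orthogonal projections $e_k$ of trace $1/\Phi_{2d-2}(s_k)$. Then $f=\sum s_ke_k$ is in $L_\Phi$ but not in $L\log^{2d-2}L$. The operator $g$ of Theorem \ref{A1} (ii) is also in $L_\Phi$. But a b.a.u.\ convergent net is eventually bounded in some nonzero corner, a contradiction.
\end{proof}

\section{Almost uniform convergence in the free group}

We first prove Theorem \ref{C2}, so let $(S_t)$ satisfy (An) and $(\Gamma_2)$. The resolvents
\[
R_t=\int_0^\infty S_u\,d\nu_t(u),\qquad d\nu_t(u)=e^{-u/t}\,\frac{du}t,
\]
are symmetric Markovian maps. We abbreviate $\Omega_{S_s}$ to $\Omega_s$.

\subsection*{Regularity of resolvents}
The point of the next estimate is that its right side is a multiple of $\psi$, and not merely of $\1$.

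\begin{lemma}\label{harnack}
Let $0\le y\le\1$ and $\psi=R_ty$. Then
\[
\Omega_s(\psi)\le3\sqrt{s/t}\;e^{s/t}\,\psi\quad(s>0),\qquad\Omega_{R_u}(\psi)\le8\sqrt{u/t}\;\psi\quad(0<u\le t/2).
\]
\end{lemma}

\begin{proof}
We begin with a version of the reverse Poincar\'e inequality \cite{BGL}. Given $u>0$, let $n=\lfloor u/s\rfloor$ and $x=S_{u-ns}y$. Telescoping and using $(\Gamma_2)$ and $x^2\le x$, we get
\[
S_{u+s}y\ge\Var_{(n+1)s}(x)=\sum_{i=0}^nS_{(n-i)s}\Var_s(S_{is}x)\ge(n+1)\Var_s(S_uy).
\]
Since $n+1\ge\sqrt{u/s}$, it follows that $\Var_s(S_uy)\le\sqrt{s/u}\;S_{u+s}y$.

For each vector $\xi$, the quantity $\langle\Var_s(x)\xi,\xi\rangle^{1/2}=\|(1-VV^*)\pi(x)V\xi\|$ is a seminorm in $x$. The Minkowski and Cauchy--Schwarz inequalities therefore give
\[
\Var_s(\psi)\le\Big(\int\sqrt{s/u}\,d\nu_t(u)\Big)\int S_{u+s}y\,d\nu_t(u)=\sqrt{\pi s/t}\;S_s\psi.
\]
Next, $S_s\psi=e^{s/t}\int_s^\infty S_uy\,d\nu_t(u)\le e^{s/t}\psi$. This formula also shows that $S_s\psi-\psi=\int\omega(u)S_uy\,d\nu_t(u)$, where $\omega=e^{s/t}\1_{(s,\infty)}-1$. Hence
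\[
|S_s\psi-\psi|^2\le\int\omega^2\,d\nu_t\int(S_uy)^2\,d\nu_t(u)\le(e^{s/t}-1)\psi\le\sqrt{s/t}\;e^{s/t}\psi.
\]
Adding the two bounds proves the first assertion. The second follows from $\Omega_{R_u}=\int\Omega_s\,d\nu_u(s)$ and $3\int_0^\infty\sqrt\sigma e^{-\sigma/2}\,d\sigma<8$.
\end{proof}

\subsection*{A covering lemma}
Fix $\varepsilon=1/50$ and scales $t_k=2^{-k}t_0$, for $1\le k\le n$. Given projections $p_1,\dots,p_n$, define
\begin{equation}\label{products}
\psi_k=R_{t_k}p_k,\qquad c_k=\1-\varepsilon\psi_k,\qquad b_0=\1,\qquad b_k=c_kc_{k-1}\cdots c_1.
\end{equation}

\begin{lemma}\label{cover}
For every choice of the projections $p_k$,
\[
\sum_{k=1}^nR_{t_k}\big(b_{k-1}^*p_kb_{k-1}\big)\le150\cdot\1,\qquad\tau(\1-b_n^*b_n)\le\sum_{k=1}^n\tau(p_k).
\]
\end{lemma}

\begin{proof}
Let $w_k=b_{k-1}^*\psi_kb_{k-1}$. Since $\varepsilon\psi_k\le\1-c_k^2\le2\varepsilon\psi_k$, we have
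\[
\varepsilon w_k\le b_{k-1}^*b_{k-1}-b_k^*b_k\le2\varepsilon w_k.
\]
Summing gives $\sum w_k\le\varepsilon^{-1}\1$. It also gives the second assertion, as $\tau(w_k)\le\tau(p_k)$.

Write $\nabla_k$ and $\pi_k$ for the objects attached to $R_{t_k}$. By \eqref{leibniz},
\[
\nabla_kb_{k-1}=-\varepsilon\sum_{j<k}\pi_k(c_{k-1}\cdots c_{j+1})\,(\nabla_k\psi_j)\,b_{j-1}.
\]
So, by Lemma \ref{harnack}, every vector $\xi$ satisfies
\[
\|(\nabla_kb_{k-1})\xi\|\le\sqrt8\,\varepsilon\sum_{j<k}2^{-(k-j)/4}\langle w_j\xi,\xi\rangle^{1/2}.
\]
We have $(\sum_{m\ge1}2^{-m/4})^2<28$. Young's inequality for convolutions then yields
\[
\sum_k\Omega_{R_{t_k}}(b_{k-1})\le224\,\varepsilon^2\sum_jw_j\le224\,\varepsilon\1.
\]
By \eqref{split}, the sum in the statement is at most $(2/\varepsilon+448\,\varepsilon)\1\le150\cdot\1$.
\end{proof}

\subsection*{Conjugation of the semigroup}
Keep the notation \eqref{products}. Define $M_j(x)=c_jxc_j$ and $W_k=M_k\cdots M_1$, so that $W_k(x)=b_kxb_k^*$. Let $\tn{T}$ be the larger of the norms of $T$ on $\M$ and on $L_1(\M)$. Then $\tn{M_j}\le1$ and $\tn{M_j^{-1}}\le(1-\varepsilon)^{-2}$. By symmetry, (An) also holds for $\tn{\cdot}$. For $t\in[t_k,2t_k]$ put $B_t=S_t-t_k\partial_tS_t$. An integration by parts shows that
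\begin{equation}\label{factor}
S_t=B_tR_{t_k}.
\end{equation}

\begin{lemma}\label{conj}
The maps $\widetilde B_t=W_{k-1}B_tW_{k-1}^{-1}$ satisfy
\[
\tn{\widetilde B_t}+t_k\tn{\partial_t\widetilde B_t}\le C_\kappa\qquad(t_k\le t\le2t_k),
\]
where $C_\kappa$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
Fix $j<k$. Let $\delta=2^{-(k-j)/12}$, and consider the commutator $\phi(\sigma)=[M_j,S_{\sigma t_k}]$ for $1\le\sigma\le4$. Here $\sigma t_k/t_j\le4\cdot2^{j-k}\le2$. By \eqref{comm} and Lemma \ref{harnack}, the norm of $\phi(\sigma)$ on $\M$ is $O(\delta^3)$. Both $M_j$ and $S_t$ are symmetric, so the norm on $L_1(\M)$ is the same. Moreover, $\tn{\phi'''}\le2\kappa$ by (An).

For $\sigma\in[1,2]$, Taylor's formula with increments $\delta$ and $2\delta$ shows that
\[
\delta\phi'(\sigma)+\tfrac12\delta^2\phi''(\sigma)\quad\text{and}\quad2\delta\phi'(\sigma)+2\delta^2\phi''(\sigma)
\]
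are both $O_\kappa(\delta^3)$. Hence $\phi'(\sigma)$ and $\phi''(\sigma)$ are $O_\kappa(\delta)$. Since $[M_j,B_{\sigma t_k}]=\phi(\sigma)-\phi'(\sigma)$, we conclude that
\begin{equation}\label{commB}
\tn{[M_j,B_t]}+t_k\tn{[M_j,\partial_tB_t]}\lesssim_\kappa2^{-(k-j)/12}.
\end{equation}
Let $U_j=M_{k-1}\cdots M_j$ and $U_k=\id$. Telescoping the maps $U_jB_tU_j^{-1}$ gives
\[
\widetilde B_t=B_t+\sum_{j<k}U_{j+1}\,[M_j,B_t]\,U_j^{-1}.
\]
We have $\tn{U_{j+1}}\le1$ and $\tn{U_j^{-1}}\le(1-\varepsilon)^{-2(k-j)}$. Our choice of $\varepsilon$ ensures that $(1-\varepsilon)^{-2}<1.05<2^{1/12}$. By \eqref{commB}, the sum and its derivative in $t$ are dominated by a convergent geometric series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C2}]
Let $f\in L_1(\M)_+$ and $\lambda>0$. Given a finite set of times, choose $t_0$ and $n$ so that the intervals $[t_k,2t_k]$, $1\le k\le n$, cover it. Since $b_{k-1}$ depends only on $p_1,\dots,p_{k-1}$, we can define recursively
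\[
F_k=b_{k-1}R_{t_k}(f)b_{k-1}^*,\qquad p_k=\1_{(\lambda,\infty)}(F_k).
\]
By symmetry and Lemma \ref{cover},
\begin{equation}\label{mass}
\lambda\sum_k\tau(p_k)\le\sum_k\|F_kp_k\|_1=\tau\Big(f\sum_kR_{t_k}(b_{k-1}^*p_kb_{k-1})\Big)\le150\,\|f\|_1.
\end{equation}

Let $t\in[t_k,2t_k]$. By \eqref{factor}, $W_{k-1}S_tf=\widetilde B_t(F_kp_k^\perp)+\widetilde B_t(F_kp_k)$, and both terms are self-adjoint. By Lemma \ref{conj}, the first has operator norm at most $C_\kappa\lambda$. The second is dominated by
\[
H_k=\big|\widetilde B_{t_k}(F_kp_k)\big|+\int_{t_k}^{2t_k}\big|\partial_s\widetilde B_s(F_kp_k)\big|\,ds,\qquad\|H_k\|_1\le2C_\kappa\|F_kp_k\|_1.
\]
The map $M_n\cdots M_k$ is positive, subunital and contractive on $L_1$. Applying it, we find that all our times satisfy
\[
b_nS_t(f)b_n^*\le C_\kappa\lambda\1+H,\qquad H=\sum_kM_n\cdots M_k(H_k).
\]
By \eqref{mass}, $\|H\|_1\le300\,C_\kappa\|f\|_1$.

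Put $e=\1_{[0,\lambda]}(H)$ and $x=b_n^*e$. Then $x^*S_t(f)x\le(C_\kappa+1)\lambda\1$. Lemma \ref{cover}, \eqref{mass} and Chebyshev's inequality give
\[
\tau(\1-xx^*)\le\tau(\1-b_n^*b_n)+\tau(e^\perp)\le(150+300\,C_\kappa)\frac{\|f\|_1}\lambda.
\]
Lemma \ref{compact} and a rescaling of $\lambda$ yield the weak type.

Finally, $\|S_tS_sy-S_sy\|_\infty\le\kappa(t/s)\|y\|_\infty$ for $y\in\M$, and the operators $S_sy$ span a dense subspace of $L_1(\M)$. Convergence follows from Lemma \ref{banach}.
\end{proof}

\subsection*{Groups acting on trees}
Theorem \ref{C1} follows from Theorem \ref{C2} and the next lemma, whose ingredients are known. Analyticity goes back to Pytlik and Szwarc \cite{PS}, see also \cite{HSS}. For the curvature condition, compare \cite{JM}.

\begin{lemma}\label{tree}
The maps $\id\otimes S_t$ of Theorem \ref{C1} form a symmetric Markovian semigroup satisfying $(\Gamma_2)$, and satisfying {\rm(An)} with $\kappa=56$.
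\end{lemma}

\begin{proof}
Attach an infinite ray to the tree. Let $X$ be the resulting vertex set, and let $c:X\to X$ move each vertex one step towards the end of that ray. The isometries
\[
J_i:\ell_2G\to\ell_2G\otimes\ell_2X,\qquad J_i\delta_g=\delta_g\otimes\delta_{c^i(g^{-1}o)}\qquad(i\ge0),
\]
have orthogonal ranges. For $|\zeta|<1$, the operator $J(\zeta)=\sum\zeta^iJ_i$ thus has norm $(1-|\zeta|^2)^{-1/2}$. The paths from two vertices $x,y$ towards the end merge, so
\[
\sum_{i,j\ge0}\zeta^{i+j}\,\1_{c^ix=c^jy}=\frac{\zeta^{\mathrm{dist}(x,y)}}{1-\zeta^2}.
\]
It follows that, for $\zeta=e^{-z}$ with $\mathrm{Re}\,z>0$, the multiplier $S_z$ with symbol $e^{-z\ell}$ is given by
\[
S_z(x)=(1-\zeta^2)\,J(\bar\zeta)^*(x\otimes\1)J(\zeta).
\]
For real $z$ this map is normal, unital and completely positive. Symmetry, trace preservation and continuity are clear from the symbol. In general, $S_z$ is holomorphic in $z$ for the completely bounded norm, and
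\[
\|S_z\|_{\mathrm{cb}}\le\frac{|1-e^{-2z}|}{1-e^{-2\mathrm{Re}\,z}}\le\frac{|z|}{\mathrm{Re}\,z}.
\]
Cauchy's estimates on the circle $|z-t|=t/2$ give (An).

Since $e^{-s\ell}$ is a normalized positive definite function, the kernel $K_s(g,h)=e^{-s\ell(g^{-1}h)}-e^{-s\ell(g)-s\ell(h)}$ is positive definite. Let $x=\sum x_g$ be a finite sum with $x_g\in\N\otimes\lambda_g$, and write $S_t$ for $\id\otimes S_t$. Then
\[
S_t\Var_s(x)-\Var_s(S_tx)=\sum_{g,h}K_s(g,h)K_t(g,h)\,x_g^*x_h\ge0
\]
by the Schur product theorem. Kaplansky's density theorem extends this to all $x$.
\end{proof}

\section{The strong maximal inequality}

We follow de Guzm\'an's iteration \cite{Gu}, as in \cite{CGP}. Majorants built from weak type projections at dyadic heights appear in \cite{CGP,Di,CR}. In \cite{CGP} one majorant has to serve infinitely many heights. This requires weights with summable reciprocals, and causes the loss of $\varepsilon$. We first cut $f$ into bounded pieces, as in extrapolation arguments \cite{Hu,HS}, and allow each piece a small additive error. Only finitely many heights then occur for each piece, and equal weights suffice.

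\begin{lemma}\label{major}
Let $(A_\alpha)$ be one of the families in Theorem \ref{B1}. Let $K\ge1$ be an integer, $\delta>0$ and $0\le h\le2^K\delta\1$. Then there is $g$ with
\[
A_\alpha h\le2\delta\1+g\ \text{ for all }\alpha,\qquad0\le g\le2^{2K}\delta\1,\qquad\tau(g)\le4\kappa K^2\tau(h).
\]
\end{lemma}

\begin{proof}
For $0\le j<K$ let $q_j$ be a weak type projection for $h$ at height $2^j\delta$, and let $q_K=\1$. Put $e_j=q_j\wedge\dots\wedge q_K$ and $p_j=e_j-e_{j-1}$. Then $e_0^\perp=p_1+\dots+p_K$, and
\[
\tau(p_j)\le\tau(q_{j-1}^\perp)\le\frac{2\kappa\,\tau(h)}{2^j\delta}.
\]
Each $x=A_\alpha h$ is positive and satisfies $e_jxe_j\le2^j\delta e_j$ for $0\le j\le K$. By the Cauchy--Schwarz inequality,
\[
x\le2e_0xe_0+2e_0^\perp xe_0^\perp\le2\delta\1+2K\sum_{j=1}^Kp_jxp_j\le2\delta\1+2K\sum_{j=1}^K2^j\delta\,p_j.
\]
Take for $g$ the last term, and note that $2K\le2^K$.
\end{proof}

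\begin{proof}[Proof of Theorem \ref{B1}]
By homogeneity and the doubling property of $\Phi_{2d-2}$, it is enough to prove (i) with $2d$ in place of $\lambda$, and (ii) with $\lambda=1$. We may assume that the right side of (ii) is finite. Write
\[
f=f\1_{[0,1]}(f)+\sum_{k\ge1}f_k,\qquad f_k=f\1_{(2^{k-1},2^k]}(f).
\]
Let $T=A^{[2]}_{\alpha_2}\cdots A^{[d]}_{\alpha_d}$. Apply Lemma \ref{major} to $f_k$ and the family $A^{[d]}$, with $\delta=2^{-k}$ and $K=2k$. Then apply it to the resulting majorant and the family $A^{[d-1]}$, with the same $\delta$ and with $K$ doubled, and so on. After $d-1$ steps we obtain $g_k\ge0$, independent of the indices, such that
\[
Tf_k\le2(d-1)2^{-k}\1+g_k,\qquad\tau(g_k)\lesssim_d\kappa^{d-1}k^{2(d-1)}\tau(f_k).
\]
On the support of $f_k$ we have $k\lesssim1+\log_+f$. Hence $g=\sum g_k$ satisfies
\[
Tf\le(2d-1)\1+g,\qquad\tau(g)\lesssim_d\kappa^{d-1}\tau\big(\Phi_{2d-2}(f)\big).
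\]
Let $q$ be a weak type projection for $g$ and the family $A^{[1]}$ at height $1$. Then $qA^{[1]}_{\alpha_1}(Tf)q\le2d\,q$ and $\tau(q^\perp)\le\kappa\tau(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A1} {\rm(i)}]
The family (R) is a composition of $d$ martingale families, each of weak type $(1,1)$ by \cite{Cu}. The family (F) is the composition of the $d$ semigroups with symbols $e^{-t|w|_r}$. The length $|\cdot|_r$ comes from the action of $\FF_d$ on its Cayley tree with all edges not labelled $a_r$ collapsed. So each of these semigroups is of weak type $(1,1)$ by Theorem \ref{C1}.

In both cases Theorem \ref{B1} gives weak type $(\Phi_{2d-2},\Phi_{2d-2})$. Convergence in operator norm holds for $\R$-valued dyadic step functions in case (R), and for finite sums $\sum c_w\lambda_w$ in case (F). These form weak-$*$ dense $*$-algebras, which are dense in $L\log^{2d-2}L$ by Kaplansky's theorem. Lemma \ref{banach} completes the proof.
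\end{proof}

\end{document}
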